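\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\bu}{\bar u}
\newcommand{\bv}{\bar v}
\newcommand{\bw}{\bar w}
\newcommand{\bx}{\bar x}
\newcommand{\so}{{\rm I}}
\newcommand{\st}{{\rm II}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{center}
{\LARGE\bf Overlaps of three Bethe vectors and the second\\[1ex]
R\'enyi entropy of the one-dimensional Bose gas}
\end{center}
\begin{center}
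Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{5mm}

\begin{abstract}
We study the entanglement of an interval of length $\ell$ in the ground state of $n$ Lieb--Liniger bosons on a ring of length $L$, at arbitrary repulsive coupling. We prove that the purity, averaged over one interparticle distance, behaves in the mean square sense as $A\,(2n\sin\frac{\pi\ell}{L})^{-1/4}$. This is the Calabrese--Cardy law with central charge one. We compute the non-universal amplitude $A$ exactly, in terms of the Barnes function and three Fredholm determinants. The same amplitude governs the bipartite fidelity of the gas. The proof starts from a Pfaffian representation for the overlap of an on-shell Bethe vector with a product of two on-shell Bethe vectors. These overlaps include the finite volume form factors of the branch point twist field, and we sum the form factor series with control of the remainder.
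\end{abstract}

\section{Introduction}

Within the algebraic Bethe ansatz \cite{KBI}, a correlation function is usually computed in three steps. A sum over partitions of Bethe parameters is reduced to one determinant, the determinant is evaluated in large volume, and the form factor series is summed. Slavnov \cite{Sla15} made the first step for a form factor of the trigonometric $GL(3)$-based models. He used the Bethe equations of both vectors and obtained a matrix that mixes their parameters. Here we apply this strategy to a sum that involves \emph{three} on-shell vectors of a $GL(2)$-invariant model, and we then carry out the other two steps. The outcome is an exact formula for the entanglement of an interacting gas.

We consider $n$ bosons on a ring of length $L$ with the Hamiltonian \cite{LL}
\begin{equation}\label{Ham}
H=-\sum_j\partial_{x_j}^2+2c\sum_{j<k}\delta(x_j-x_k),\qquad c>0 .
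\end{equation}
The density is $D=n/L$, and $\gamma=c/D$. Let $\hat\rho_\ell$ be the reduced density matrix of an interval of length $\ell$ in the ground state. Its purity is $\cP(\ell)=\tr\hat\rho_\ell^{\,2}$, and $-\ln\cP(\ell)$ is the second R\'enyi entropy. Conformal field theory \cite{HLW,CC} predicts
\begin{equation}\label{CC}
-\ln\cP(\ell)\simeq\frac14\ln\Bigl(2n\sin\frac{\pi\ell}{L}\Bigr)-\ln A(\gamma),
\end{equation}
but it gives no information on $A(\gamma)$. For free fermions the constant was found by Jin and Korepin \cite{JK}, and for the impenetrable gas, $\gamma=\infty$, in \cite{CMV}. Both calculations rely on the Wick theorem. For finite $\gamma$ the constant was estimated by quantum Monte Carlo \cite{HRMD}. To our knowledge no formula for it has been proposed.

Our main result, theorem~\ref{Main}, gives $A(\gamma)$ for all $\gamma>0$. It proves \eqref{CC} for all but a vanishing fraction of the values of $\ell$, once the purity is averaged over one interparticle distance. This average removes the parity oscillations \cite{CCEN}, which we do not estimate. The theorem also gives the exact asymptotics of the bipartite fidelity \cite{DS} for a ring cut into two equal rings. That geometry was treated for free fermion models in \cite{MPL}.

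Form factor expansions of entanglement entropies were introduced for massive field theories in \cite{CCD}. In finite volume the required form factors are overlaps of three Bethe vectors. Such overlaps also occur as structure constants in gauge theory \cite{EGSV}. There, products of determinants are known for special polarizations \cite{Fod,KKN}, and Pfaffians have appeared in the hexagon approach \cite{BCK,BGHV}. We have not found the Pfaffian of proposition~\ref{P-Pf} in this literature. In the large volume analysis we extract Cauchy determinants as in \cite{Sla90,KKMST09}, and we sum over particle--hole excitations as in \cite{KKMST11}. The rest of the spectrum is controlled by an analog of the $f$-sum rule.

Sections~\ref{S-N} and~\ref{S-BV} fix the notation and recall the known facts that we use. Section~\ref{S-DR} expresses the purity through overlaps, and section~\ref{S-MR} states the results. Section~\ref{S-SI} lists three auxiliary lemmas. We derive the finite size formulas in section~\ref{S-DP}, find their asymptotics in section~\ref{S-LV}, and sum the series in section~\ref{S-FS}. Section~\ref{S-D} discusses the strong coupling limit and what remains open. The appendices prove the auxiliary lemmas and the positivity of $A(\gamma)$.

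\section{Notation}\label{S-N}

Fix $\eta\ne0$ and put
\[
g(x,y)=\frac{\eta}{x-y},\qquad f(x,y)=1+g(x,y),\qquad F^\pm(z)=F(z\pm\eta).
\]
A bar denotes a set of variables, and $\bu_j=\bu\setminus u_j$. A function of a set means the product over that set, for example $F(\bu)=\prod_jF(u_j)$. We also write
\[
\Delta(\bx)=\prod_{j<k}(x_k-x_j),\qquad R(\bx)=\prod_{j,k}(x_j-x_k+\eta).
\]
The monic polynomials with roots $\bu$, $\bv$, $\bw$ are $U$, $V$, $W$. The symbol $\doteq$ means equality up to a sign that depends only on the cardinalities of the sets.

We often take the determinant of a list of linear forms. The coordinates of a polynomial are then its coefficients. The coordinates of a rational function that vanishes at infinity are the coefficients of its partial fractions. We write $[F]_v$ for the coefficient of $(z-v)^{-2}$ in the Laurent series of $F$ at $v$.

\section{Bethe vectors}\label{S-BV}

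All facts in this section can be found in \cite{KBI} or in the papers cited. Consider a $GL(2)$-invariant monodromy matrix with vacuum eigenvalues $\lambda_1,\lambda_2$, and put $r=\lambda_1/\lambda_2$. The Bethe vector $\mathbb B(\bu)$ is $T_{12}(\bu)|0\rangle/\lambda_2(\bu)$, and the dual vector $\mathbb C(\bu)$ is $\langle0|T_{21}(\bu)/\lambda_2(\bu)$. They are on-shell if
\begin{equation}\label{BE}
r(u_j)=\frac{f(u_j,\bu_j)}{f(\bu_j,u_j)}=-\frac{U^+(u_j)}{U^-(u_j)} .
\end{equation}
If $\bv$ is on-shell, $\#\bx=\#\bv$ and $V_j(z)=V(z)/(z-v_j)$, then \cite{Sla89}
\begin{equation}\label{Sl}
S(\bv|\bx)=\mathbb C(\bv)\mathbb B(\bx)\doteq\frac1{\Delta(\bv)\Delta(\bx)}
\det\Bigl[g(x_k,v_j)\bigl(V_j^+(x_k)-r(x_k)V_j^-(x_k)\bigr)\Bigr].
\end{equation}

In a composite model \cite{IK} one has $T=T^{(2)}T^{(1)}$ and $r=r_1r_2$. Let $\bv$, $\bw$, $\bu$ be on-shell for $T^{(1)}$, $T^{(2)}$, $T$, with cardinalities $m_1$, $m_2$, $m=m_1+m_2$. The coproduct formula for Bethe vectors gives
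\begin{equation}\label{S3}
\cS=\bigl(\mathbb C^{(1)}(\bv)\otimes\mathbb C^{(2)}(\bw)\bigr)\mathbb B(\bu)
=\sum r_2(\bu_\so)f(\bu_\st,\bu_\so)\,S^{(1)}(\bv|\bu_\so)\,S^{(2)}(\bw|\bu_\st).
\end{equation}
The sum runs over the partitions of $\bu$ into two subsets with $\#\bu_\so=m_1$. We eliminate $r_1(u_j)$ by \eqref{BE}. Then $\cS$ is a rational function of the independent variables $\bu$, $\bv$, $\bw$ and $r_2(u_j)$.

For the Bose gas on a ring of length $\cL$ we take $\eta=ic$ and $r(z)=e^{i\cL z}$, the complex conjugate of the convention of \cite{KBI}. Put
\[
\theta(z)=2\arctan\frac zc,\qquad K=\theta',\qquad
\Xi_{\bu}(z)=\frac1{2\pi}\Bigl(\cL z+\sum_k\theta(z-u_k)\Bigr).
\]
For any $J_1<\dots<J_M$ in $\ZZ+\frac{M+1}2$ the equations $\Xi_{\bu}(u_k)=J_k$ have a unique real solution \cite{YY}. The resulting vectors form an orthogonal basis of the $M$-particle space \cite{Dor}. They have energy $E(\bu)=\sum u_k^2$ and momentum $\frac{2\pi}\cL\sum J_k$. The ground state has $J_k=k-\frac{M+1}2$. Up to a phase, $\mathbb C(\bu)$ is the adjoint of $\mathbb B(\bu)$, and \cite{Kor}
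\begin{equation}\label{norm}
\|\mathbb B(\bu)\|^2=\frac{|R(\bu)|}{\Delta(\bu)^2}\det\mathsf G_{\bu},\qquad
(\mathsf G_{\bu})_{jk}=2\pi\,\Xi_{\bu}'(u_j)\delta_{jk}-K(u_j-u_k).
\end{equation}
The Fermi rapidity $q$ and the density of roots $\rho$ are defined by \cite{LL}
\begin{equation}\label{Lieb}
2\pi\rho(z)=1+\int_{-q}^qK(z-y)\rho(y)\,dy,\qquad\int_{-q}^q\rho(y)\,dy=D .
\end{equation}

\section{The doubled ring}\label{S-DR}

For the Bose gas, $\bv$ always denotes the ground state of $n$ particles on the ring of length $L$. The set $\bu$ denotes any Bethe state of $2n$ particles on the ring of length $2L$. Its quantum numbers are $J_k\in\ZZ+\frac12$. The ground state of the doubled ring is $\bu^0$, with quantum numbers $J^0_k$.

Place one copy of the normalized state $\bv$ on $[0,L)$ and another on $[L,2L)$. This defines a unit vector $\Phi_0$ in the Fock space of the doubled ring. Let $\Phi_\ell$ be its translate by $\ell$. The state $\bv$ is translation invariant. Hence, for $0\le\ell\le L$, the vector $\Phi_\ell$ is obtained from $\Phi_0$ by exchanging the intervals $[0,\ell)$ and $[L,L+\ell)$. The expectation value of this exchange is the purity, so $\cP(\ell)=\langle\Phi_0,\Phi_\ell\rangle$. Therefore
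\begin{equation}\label{series}
\cP(xL)=\sum_{\bu}\cF(\bu)\,e^{2\pi ik(\bu)x},\qquad
\cF(\bu)=\frac{|\cS|^2}{\|\mathbb B(\bv)\|^4\|\mathbb B(\bu)\|^2},\qquad k(\bu)=\frac12\sum_lJ_l ,
\end{equation}
where $\cS$ is \eqref{S3} with $\bw=\bv$ and $r_1=r_2=e^{iLz}$. The numbers $\cF(\bu)$ are the squared form factors of the twist field, and their sum is $1$. Since $\Phi_L=\Phi_0$, they vanish unless $k(\bu)$ is an integer. We extend $\cP$ periodically. The number $\cF(\bu^0)$ is the bipartite fidelity.

\section{Main results}\label{S-MR}

We begin with the general composite model. For $x,y\in\bw\cup\bu$, $z\in\bv\cup\bw$ and $u\in\bu$ put
\begin{align*}
\mathsf A(x,y)&=\frac{r_2(y)}{x-y-\eta}+\frac{r_2(x)}{x-y+\eta},\\
\mathsf B(z,u)&=W(u)\Bigl[\frac{V^-(u)}{U^-(u)}\Bigl(\frac1{z-u+\eta}-\frac1{z-u}\Bigr)
+r_2(u)\frac{V^+(u)}{U^+(u)}\Bigl(\frac1{z-u}-\frac1{z-u-\eta}\Bigr)\Bigr].
\end{align*}
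Here $r_2(w)=-W^+(w)/W^-(w)$ for $w\in\bw$. Let $\zeta=U/(VW^-)$. Define a skew-symmetric $2m\times2m$ matrix $\mathsf N$, indexed by $\bv\cup\bw\cup\bu$, by
\[
\begin{aligned}
\mathsf N_{vv'}&=\mathsf N_{vw}=0,\qquad &\mathsf N_{ww'}&=\mathsf A(w,w'),\qquad \mathsf N_{uu'}=\mathsf A(u,u'),\\
\mathsf N_{vu}&=\mathsf B(v,u), &\mathsf N_{wu}&=\mathsf A(w,u)+\zeta(w)\mathsf B(w,u).
\end{aligned}
\]

\begin{prop}\label{P-Pf}
The overlap of three on-shell Bethe vectors is
\begin{equation}\label{Pf}
\cS\doteq\frac{R(\bu)R(\bw)}{\Delta(\bu)\Delta(\bv)\Delta(\bw)W(\bu)}\,\Pf\mathsf N .
\end{equation}
\end{prop}

For equal factors the square of the Pfaffian splits into two determinants. In the setting of section~\ref{S-DR} put
\[
\omega=\frac U{V^2},\qquad a(z)=e^{iLz}\frac{V^-(z)}{V^+(z)},\qquad
\cH_k=\{p/V^k:\ p\text{ a polynomial},\ \deg p<kn\}.
\]
Let $\cD_1$ be the determinant of the following $2n$ forms in $(\alpha,\beta)\in\cH_1\oplus\cH_1$:
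\begin{equation}\label{D1}
\bigl(\beta+\alpha^+-a(\alpha+\beta^-)\bigr)(u),\qquad u\in\bu .
\end{equation}
Let $\cD_2$ be the determinant of the following $4n$ forms in $(\phi,\psi)\in\cH_2\oplus\cH_2$:
\begin{equation}\label{D2}
\begin{gathered}
{}[\phi+\omega^-\psi-\omega\psi^-]_v,\qquad[\phi-\omega^+\psi+\omega\psi^+]_v,\qquad v\in\bv,\\
\bigl((1+a)\phi+(\omega^+-a\omega^-)\psi-\phi^+-a\phi^-\bigr)(u),\qquad u\in\bu .
\end{gathered}
\end{equation}

\begin{prop}\label{P-FF}
If $\bu\cap\bv=\emptyset$, then
\begin{equation}\label{FF}
\cF(\bu)=\frac{|\cD_1\cD_2|}{|\omega^+(\bu)|\,\det\mathsf G_{\bu}\,(\det\mathsf G_{\bv})^2}.
\end{equation}
\end{prop}

We now describe the amplitude. Let $\Gamma$ be a positively oriented ellipse with foci $\pm q$ in the strip $|\mathrm{Im}\,z|<c/4$. Let $\kappa(z)=\bigl(\frac{z-q}{z+q}\bigr)^{1/4}$, with the cut $[-q,q]$ and $\kappa(\infty)=1$. For $\epsilon=\pm1$ let $\mathsf S^\pm_\epsilon$ be the integral operators on $\Gamma$ whose kernels with respect to $dz'$ are
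\[
\mathsf S^\pm_\epsilon(z,z')=\frac1{2\pi i}\,\frac{\bigl(\kappa(z\pm ic)/\kappa(z')\bigr)^{\epsilon}}{z-z'\pm ic}.
\]
Define three Fredholm determinants:
\begin{equation}\label{ddd}
\begin{gathered}
d_0=\det\Bigl(1-\frac K{2\pi}\Bigr),\qquad
d_1=\det\Bigl(\delta_{\epsilon\epsilon'}+\frac i2\bigl(\epsilon\,\mathsf S^-_{\epsilon'}-\epsilon'\,\mathsf S^+_{\epsilon'}\bigr)\Bigr)_{\epsilon,\epsilon'=\pm1},\\
d_2=\det\Bigl(1-\frac{\mathsf S_1^+-i\,\mathsf S_1^-}{1-i}\Bigr).
\end{gathered}
\end{equation}
They are taken in $L^2(-q,q)$, $L^2(\Gamma)\oplus L^2(\Gamma)$ and $L^2(\Gamma)$, respectively. With $G$ the Barnes function, put
\begin{equation}\label{Amp}
A(\gamma)=G\bigl(\tfrac34\bigr)^4G\bigl(\tfrac54\bigr)^4
\Bigl(\frac D{2q\rho(q)}\Bigr)^{1/4}\,\frac{|d_1d_2^{\,2}|}{d_0^{\,3}} .
\end{equation}

\begin{thm}\label{Main}
Fix $c>0$ and $D>0$, and let $n=DL\to\infty$. Then $A(\gamma)>0$, and the following hold.
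\begin{enumerate}
\item[(i)] The bipartite fidelity is $\cF(\bu^0)=A(\gamma)\,n^{-1/4}(1+o(1))$.
\item[(ii)] The measures $n^{1/4}\cP(xL)\,dx$ on $[0,1]$ converge weakly to $A(\gamma)(2\sin\pi x)^{-1/4}dx$.
\item[(iii)] Let $\overline\cP(\ell)$ be the mean of $\cP$ over $[\ell-\frac1{2D},\ell+\frac1{2D}]$. Then
\[
n^{1/4}\,\overline\cP(xL)\longrightarrow A(\gamma)\,(2\sin\pi x)^{-1/4}\qquad\text{in }L^2(0,1).
\]
In particular, $-\ln\overline\cP(xL)-\frac14\ln(2n\sin\pi x)$ converges in measure to $-\ln A(\gamma)$.
\end{enumerate}
\end{thm}

\section{Summation identities and estimates}\label{S-SI}

The first lemma is a sum rule at fixed momentum. It holds although $\Phi_0$ itself has infinite mean energy on the doubled ring.

\begin{lemma}\label{L-sum}
For every integer $k$,
\[
\sum_{\bu:\ k(\bu)=k}\bigl(E(\bu)-2E(\bv)\bigr)\cF(\bu)\le\frac{8n}{L^2}.
\]
\end{lemma}

We measure the excitation of a state by
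\[
N_0(\bu)=\sum_l|J_l-J_l^0|,\qquad N(\bu)=\min_{j\in\ZZ}\sum_l|J_l-J_l^0-j| .
\]

\begin{lemma}\label{L-roots}
The following hold with constants that depend only on $c$ and $D$.
\begin{enumerate}
\item[(a)] $v_n=-v_1=q+O(1/n)$, and $\Xi_{\bv}'/L\to\rho$ uniformly on $\mathbb R$ with all derivatives.
\item[(b)] $N(\bu)\le C+CL\bigl(E(\bu)-2E(\bv)\bigr)$ for every state $\bu$.
\item[(c)] Put $\delta=(1+N_0(\bu))/n$. Then $|u_l-v_{\lceil l/2\rceil}|\le C\delta$. For every $C^2$ function $h$ on an interval containing $[-q,q]$, $\bu$, $\bu^0$ and $\bv$,
\[
\Bigl|\sum_lh(u_l)-2\sum_jh(v_j)\Bigr|\le C\delta\,\|h\|_{C^2}.
\]
\end{enumerate}
\end{lemma}

For a partition $\lambda$ put $M_\tau(\lambda)=\prod_{\square\in\lambda}(\tau-c_\square)^2/h_\square^2$, where $c_\square$ is the content and $h_\square$ the hook length of a box. The Cauchy identity for Schur functions gives \cite{KOV}
\begin{equation}\label{Cauchy}
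\sum_\lambda M_\tau(\lambda)\,t^{|\lambda|}=(1-t)^{-\tau^2},\qquad|t|<1 .
\end{equation}
Let $\tau_R,\tau_L\in\ZZ\pm\frac14$ have an integer sum, and put $n'=n-\tau_R-\tau_L$. For two partitions $\lambda^R,\lambda^L$ define
\begin{equation}\label{Z}
x_i=i+\tau_L+\lambda^R_{n'+1-i}-\lambda^L_i\quad(1\le i\le n'),\qquad
Z=\frac{\Delta(\bx)^2\,\Delta(1,\dots,n)^2}{(2\pi^2)^{n'}\,n^{(n'-n)^2}\prod_{i=1}^{n'}\prod_{j=1}^n(x_i-j)^2}.
\end{equation}
Up to normalization, $Z$ is the weight of a $zw$-measure \cite{Ols}.

\begin{lemma}\label{L-Z}
If $\tau_R,\tau_L=O(n^{1/4})$ and $|\lambda^R|,|\lambda^L|=O(n^{1/2})$, then uniformly
\[
Z\le(1+o(1))\prod_{e=R,L}n^{-\tau_e^2}\,G(1+\tau_e)^2M_{\tau_e}(\lambda^e).
\]
For fixed $\tau_e$ and $\lambda^e$ this is an asymptotic equality.
\end{lemma}

The three lemmas are proved in appendices~\ref{A-sum}--\ref{A-Z}.

\section{Derivation of the Pfaffian representation}\label{S-DP}

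We use a recursion of Korepin's type \cite{Kor} to remove the set $\bv$. The remaining case $m_1=0$ then follows from a hidden symmetry between $\bv$ and $\bw$.

\subsection{Recursion}\label{SS-rec}

Both sides of \eqref{Pf} are symmetric in each of the three sets. Consider them as functions of $v_1$. By \eqref{Sl} and \eqref{S3}, $\cS$ vanishes at infinity and has only simple poles, at the points of $\bu$. The pole at $u_1$ comes from the terms with $u_1\in\bu_\so$. In its residue, \eqref{Sl} reduces to the same expression with $r_1(x)$ replaced by $r_1(x)f(u_1,x)/f(x,u_1)$. This replacement puts $\bu_1$ on-shell. Using \eqref{BE} for $u_1$ we find
\begin{equation}\label{res}
\mathop{\rm Res}_{v_1=u_1}\cS\doteq
\eta\bigl[r_2(u_1)f(\bu_1,u_1)f(u_1,\bv_1)-f(u_1,\bu_1)f(\bv_1,u_1)\bigr]\,\cS' ,
\end{equation}
where $\cS'$ is the overlap for $\bv_1,\bw,\bu_1$ with the same values $r_2(u_j)$.

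Now consider the right side of \eqref{Pf}. The poles of $\mathsf B(v_1,u)$ at $v_1=u\pm\eta$ are cancelled by $V^\pm(u)$. The pole of $\zeta(w)$ at $v_1=w$ disappears if we subtract $\zeta(w)$ times the row and column $v_1$ from the row and column $w$. The Pfaffian vanishes at $v_1=v_k$. As $v_1\to\infty$, the row $v_1$ is $O(1/v_1)$, the other rows $v_k$ are $O(v_1)$, and the block indexed by $\bw\cup\bu$ is bounded. Thus $\Pf\mathsf N/\Delta(\bv)=O(1/v_1)$, and its only poles are at $\bu$.

At $v_1=u_1$ the only singular entries are $\mathsf N_{v_1u_1}=-\mathsf N_{u_1v_1}$. The residue is
\[
W(u_1)\Bigl[r_2\frac{V_1^+}{U_1^+}-\frac{V_1^-}{U_1^-}\Bigr](u_1),\qquad U_1(z)=\frac{U(z)}{z-u_1}.
\]
The complementary submatrix depends on $U$ and $V$ only through their ratio, so it is the matrix $\mathsf N$ of the reduced sets. The prefactor in \eqref{Pf} is $\pm\eta\,(U_1^+U_1^-/U_1V_1W)(u_1)$ times the reduced prefactor. Hence the right side of \eqref{Pf} satisfies \eqref{res} too. By the symmetry in $\bu$, the relative sign is the same at all poles.

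Therefore \eqref{Pf} for $(m_1-1,m_2)$ implies \eqref{Pf} for $(m_1,m_2)$. In particular, \eqref{Pf} holds for $m_2=0$.

\subsection{A symmetric determinant}

Put $P=VW$. For polynomials $\mathsf x,\mathsf y$ of degree less than $m$ and $p_1$ of degree less than $2m$ define
\[
X=U^-\mathsf x-U\mathsf x^-,\quad Y=P^-\mathsf y-P\mathsf y^-,\quad
t_1=p_1+X,\quad t_2=Y-p_1,\quad p_2=Y-t_1 .
\]
Let $\cD$ be the determinant of the following $4m$ forms in $(\mathsf x,\mathsf y,p_1)$:
\begin{equation}\label{forms}
\begin{gathered}
t_1(v),\quad p_1^+(v)\quad(v\in\bv),\qquad t_2(w),\quad p_2^+(w)\quad(w\in\bw),\\
e_1(u)=\Bigl(\frac{t_1^+}{V^+}-r_2\frac{p_1}{V^-}\Bigr)(u),\qquad
e_2(u)=\Bigl(\frac{t_2^+}{W^+}-r_1\frac{p_2}{W^-}\Bigr)(u)\qquad(u\in\bu).
\end{gathered}
\end{equation}

\begin{lemma}\label{L-D}
$r_2(\bu)\,\cD\doteq R(\bu)^2R(\bw)^2\,V^+(\bw)V^-(\bw)\,V(\bu)^2\det\mathsf N$.
\end{lemma}

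\begin{proof}
Allow $X=U^-\mathsf x_1-U\mathsf x_2^-$ with independent $\mathsf x_1,\mathsf x_2$, and add the $m$ forms $(\mathsf x_1-\mathsf x_2)(z)$, $z\in\bv\cup\bw$. This multiplies $\cD$ by $\pm\Delta(\bv\cup\bw)$. The map $(\mathsf x_1,\mathsf x_2)\mapsto X$ has determinant $\pm R(\bu)$, the resultant of $U$ and $U^-$. So in the coordinates $(t_1,p_1,\mathsf y)$ the $5m$ forms have determinant $\pm\Delta(\bv\cup\bw)\cD/R(\bu)$.

We eliminate the $3m$ forms $t_1(v)$, $p_1^+(v)$, $t_2(w)$, $p_2^+(w)$, $e_1(u)$. Note that
\[
t_2(w)=P^-(w)\mathsf y(w)-p_1(w),\qquad p_2^+(w)=-P^+(w)\mathsf y(w)-t_1^+(w).
\]
Put $\bx=\bw\cup\bu$. The common kernel of these forms is parametrized by a vector $b$ indexed by $\bv\cup\bx$:
\begin{gather*}
p_1=V^-WU\varrho_1,\qquad t_1^+=V^+WU\varrho_2,\qquad\mathsf y=P\phi,\\
\varrho_1=\sum_{x\in\bx}\frac{b_x}{z-x},\qquad\varrho_2=\sum_{x\in\bx}\frac{r_2(x)b_x}{z-x},\qquad
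\phi=\sum_{v\in\bv}\frac{b_v}{z-v}+\sum_{w\in\bw}\frac{\zeta(w)b_w}{z-w}.
\end{gather*}
The elimination produces three factors.
\begin{itemize}
\item We take as coordinates the values of $t_1$ on $\bv\cup(\bx+\eta)$, of $p_1$ on $(\bv+\eta)\cup\bx$, and of $\mathsf y$ on $\bv\cup\bw$. This gives $\Delta(\bv)^2\Delta(\bx)^2V^+(\bx)V^-(\bx)\Delta(\bv\cup\bw)$.
\item The $3m$ forms are triangular in $t_1(v)$, $p_1^+(v)$, $\mathsf y(w)$, $t_1^+(w)$, $t_1^+(u)$. This gives $P^-(\bw)/V^+(\bu)$.
\item We pass from $\mathsf y(v)$, $p_1(x)$ to $b$. This gives the inverse of $\Delta(\bv)^2W(\bv)\Delta(\bx)^2V^-(\bx)$.
\end{itemize}
Hence
\begin{equation}\label{elim}
\cD\doteq R(\bu)R(\bw)\frac{V^+(\bw)V^-(\bw)}{V(\bw)}\,\cD',
\end{equation}
where $\cD'$ is the determinant of the remaining $2m$ forms in the coordinates $b$.

We compute these forms. Since $Y=PP^-(\phi-\phi^-)$ and $r_1r_2=-U^+/U^-$ on $\bu$, we have at $u\in\bu$
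\[
\frac{r_2\,e_2}{U^+V}=W\Bigl[r_2\frac{V^+}{U^+}(\phi^+-\phi)+\frac{V^-}{U^-}(\phi-\phi^-)\Bigr]-r_2\varrho_1^+-\varrho_2^-=-(\mathsf Nb)_u .
\]
Next, let $Q$ be the sum of the polar part of $p_1/(UU^-)$ at $\bu$ and the polar part of $t_1/(UU^-)$ at $\bu+\eta$. Then $Q^+(z)-Q(z)=\sum_u\mathsf B(z,u)b_u$. Separating the poles in $(t_1-p_1)/(UU^-)=\mathsf x_1/U-(\mathsf x_2/U)^-$ gives
\[
\frac{\mathsf x_1}U=\frac{t_1}{UU^-}-Q,\qquad\Bigl(\frac{\mathsf x_2}U\Bigr)^-=\frac{p_1}{UU^-}-Q .
\]
Thus $\mathsf x_1-\mathsf x_2=V(W^-\varrho_2^--W^+\varrho_1^+)+U(Q^+-Q)$. This equals $U(v)(\mathsf Nb)_v$ at $v\in\bv$, and $V(w)W^-(w)(\mathsf Nb)_w$ at $w\in\bw$. Therefore
\[
\cD'\doteq V(\bu)^2\,V(\bw)R(\bw)R(\bu)\,r_2(\bu)^{-1}\det\mathsf N,
\]
and \eqref{elim} gives the lemma.
\end{proof}

By lemma~\ref{L-D}, the square of \eqref{Pf} reads
\begin{equation}\label{sq}
\frac{\cS^2}{r_2(\bu)}\doteq\frac{\cD}{\Delta(\bu)^2\Delta(\bv)^2\Delta(\bw)^2\,P(\bu)^2\,V^+(\bw)V^-(\bw)} .
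\end{equation}
Conversely, \eqref{sq} implies \eqref{Pf}, because both sides of \eqref{Pf} are rational functions with rational coefficients.

Now exchange $(\bv,r_1)$ and $(\bw,r_2)$. The right side of \eqref{sq} changes at most by a sign, as we see by taking $p_2$ instead of $p_1$ as a coordinate. The Bethe equations give $r(\bu)=1$ and $r(\bu_\st)f(\bu_\so,\bu_\st)=f(\bu_\st,\bu_\so)$. So the exchange turns the sum \eqref{S3} into $\cS/r_2(\bu)$, and the left side of \eqref{sq} is invariant.

We know \eqref{sq} for $m_2=0$, so it holds for $m_1=0$. The recursion of section~\ref{SS-rec} now proves proposition~\ref{P-Pf}.

\subsection{Equal factors}

Both sides of \eqref{sq} are regular at $\bw=\bv$. Let also $r_1=r_2$ and $m=2n$. Replace each pair of forms in \eqref{forms} by its sum and difference, and use $p=p_1-p_2=t_1-t_2$ as a coordinate instead of $p_1$. The two factors $2^{2m}$ cancel. The differences involve only $p$. The sums involve only $t_1+t_2=Y+X$ and $p_1+p_2=Y-X$. Thus $\cD$ is a product of two determinants.

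The differences are $p(v)$, $p^+(v)$ and $(p^+/V^+-r_2p/V^-)(u)$. The first $2n$ of them give the factor $\Delta(\bv)^2R(\bv)$ and force $p=VV^-p_0$ with $\deg p_0<2n$. The substitution $p_0=VV^-(\alpha+\beta^-)$ cancels this factor. The remaining forms become $V(u)^2V^+(u)$ times the forms \eqref{D1}.

In the sums put $\mathsf x=V^2\psi$ and $\mathsf y=V^2\phi$. This change of coordinates gives $\Delta(\bv)^{-8}$, and
\[
Y\pm X=(VV^-)^2\bigl(\phi-\phi^-\pm(\omega^-\psi-\omega\psi^-)\bigr).
\]
The three types of forms become those of \eqref{D2}, multiplied by $(V'V^-)(v)^2$, $-(V'V^+)(v)^2$ and $-V(u)^2V^+(u)$, respectively.

Altogether $\cD\doteq R(\bv)^4V(\bu)^4V^+(\bu)^2\cD_1\cD_2$, and \eqref{sq} becomes
\[
|\cS|^2=\frac{|R(\bv)^2\,V^+(\bu)^2\,\cD_1\cD_2|}{\Delta(\bu)^2\Delta(\bv)^4}.
\]
Dividing by the norms \eqref{norm} we obtain proposition~\ref{P-FF}.

\section{Large volume asymptotics}\label{S-LV}

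Fix $\Lambda\ge1$, and call a state \emph{low} if $N_0\le\Lambda\sqrt n$. In this section all states are low, $n$ is large, and constants may depend on $\Lambda$. As before, $\delta=(1+N_0)/n$. By lemma~\ref{L-roots}, all roots lie in a fixed real interval inside $\Gamma$. Norms of test functions refer to this interval.

\subsection{Two sublattices}

Put $\xi=\frac12(\Xi_{\bu}+n+1)$. The set $\bu$ splits into two subsets $\bu_\pm$, on which $\xi\in\ZZ\pm\frac14$. In the ground state $\xi$ takes on $\bu_\pm$ the values $j\pm\frac14$, $1\le j\le n$. A low state differs from it only near the two ends. Suppose that $\bu_+$ gains $s_R$ points at the right end and $s_L$ at the left end. Then $\bu_-$ loses as many. Put
\[
\tau_R=-\tfrac14-s_R,\qquad\tau_L=\tfrac14-s_L,\qquad s=s_R+s_L,\qquad\sigma=1+|s_R|+|s_L| .
\]
The values of $\xi$ on $\bu_\pm$ have the form \eqref{Z}, with parameters $\pm\tau_R,\pm\tau_L$ and partitions $\lambda^R_\pm,\lambda^L_\pm$. Let $Z_\pm$ be the corresponding weights. Counting the displacements gives $N_0=N_R+N_L$ and $2k(\bu)=N_R-N_L$, where
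\begin{equation}\label{level}
N_R=2|\lambda^R_+|+2|\lambda^R_-|+s_R(2s_R+1),\qquad N_L=2|\lambda^L_+|+2|\lambda^L_-|+s_L(2s_L-1).
\end{equation}
In particular $\sigma=O(n^{1/4})$.

\begin{prop}\label{P-as}
For all low states $\cF(\bu)\le e^{C\sigma^2}Z_+Z_-$. If $s_R=s_L=0$ and the four partitions are fixed, then
\[
\frac{\cF(\bu)}{Z_+Z_-}\longrightarrow\Bigl(\frac D{2q\rho(q)}\Bigr)^{1/4}\frac{|d_1d_2^{\,2}|}{d_0^{\,3}} .
\]
\end{prop}

We refer to the second situation as a \emph{fixed state}. The proof takes the rest of this section.

Let $\Omega$ be the interior of a slightly larger ellipse than $\Gamma$. Lemma~\ref{L-roots}(c) with $h=\ln(z-\cdot)$ gives $\ln\omega=O(\delta)$ on $\Gamma$ and on $\Omega\pm\eta$. So in $\Omega$ we can write
\[
\omega^\pm=\mu\,e^{\pm i\chi},\qquad\ln\mu=O(\delta),\qquad\chi=O(\delta),
\]
where $\mu$ and $\chi$ are analytic, and real on the real axis. Since $e^{i\theta(z)}=-(z-\eta)/(z+\eta)$, we have $\Xi_{\bu}-2\Xi_{\bv}=-\chi/\pi$ and $a=-e^{2\pi i\xi+i\chi}$. Therefore
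\begin{equation}\label{axi}
\xi(v_j)=j-\frac{\chi(v_j)}{2\pi},\qquad a(u)=\mp ie^{i\chi(u)}\quad(u\in\bu_\pm),\qquad\frac{\xi'}L\to\rho .
\end{equation}

Put $\nu_\pm(h)=\sum_{u\in\bu_\pm}h(u)-\sum_{v\in\bv}h(v)$. As a function of $\xi$, the function $h$ has Lipschitz constant $O(\|h'\|_\infty/n)$. Apart from $O(\sigma)$ points, the points of $\bu_\pm$ can be paired with those of $\bv$. The displacements in $\xi$ are then $\pm\frac14$, with errors whose sum is $O(1+N_0)$. Hence
\begin{equation}\label{nu}
|\nu_\pm(h)|\le C\sigma\|h\|_{C^1},\qquad\text{and}\qquad
\nu_\pm(h)\to\pm\frac{h(q)-h(-q)}4\quad\text{for a fixed state}.
\end{equation}
The limit is that of the Riemann sum $\pm\frac14\sum_jh'(v_j)/\xi'(v_j)$.

Let $\omega_\pm(z)=\prod_{u\in\bu_\pm}(z-u)/V(z)$. By \eqref{nu}, $\ln|\omega_\pm|=O(\sigma)$ on $\Gamma$. For a fixed state $\omega_\pm\to\kappa^{\pm1}$ uniformly on $\Gamma$.

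\subsection{Extraction of Cauchy determinants}

Let $\cH\subset L^2(\Gamma)$ consist of the functions that are analytic outside $\Gamma$ and vanish at infinity. The Cauchy projection
\[
(\Pi h)(z)=\frac1{2\pi i}\oint_\Gamma\frac{h(z')\,dz'}{z-z'},\qquad z\text{ outside }\Gamma,
\]
is a bounded projection onto $\cH$. It maps a function meromorphic inside $\Gamma$ to the sum of its polar parts. Put
\[
\Pi_\pm h=\omega_\pm\Pi(h/\omega_\pm),\qquad
\cC=\Bigl|\frac{\Delta(\bu_+)\Delta(\bu_-)\Delta(\bv)^2}{V(\bu)}\Bigr| .
\]

\begin{lemma}\label{L-red}
Let $k\in\{1,2\}$. Let $\cT_\pm:\cH\oplus\cH\to L^2(\Gamma)$ be operators whose $j$-th singular values are at most $Ce^{-j/C}$. Assume that each $\cT_\pm F$ is meromorphic inside $\Gamma$, with poles only at $\bv$ and of order at most $k$. For $F=(F_+,F_-)$ put $g_\pm=F_\pm+\cT_\pm F$.

Consider on $\cH_k\oplus\cH_k$ the forms $g_\pm(u)$, $u\in\bu_\pm$, together with the forms $[g_\pm]_v$, $v\in\bv$, if $k=2$. Their determinant is $\pm\cC d$ with $|d|\le e^{C\sigma^2}$. If $s=0$, then $d$ is the Fredholm determinant of $1+(\Pi_+\cT_+,\Pi_-\cT_-)$ on $\cH\oplus\cH$.
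\end{lemma}

\begin{proof}
For every $F\in\cH\oplus\cH$ the function $\Pi_\pm g_\pm$ has the form $p_\pm/V^k$, with a polynomial $p_\pm$ of degree less than $kn\pm s$. The difference $g_\pm-\Pi_\pm g_\pm$ is $\omega_\pm$ times a function analytic inside $\Gamma$. So the forms take the same values on $g_\pm$ and on $\Pi_\pm g_\pm$.

As forms in the coefficients of $p_\pm$ they have a Vandermonde determinant. Up to sign it is $\Delta(\bu_\pm)/V(\bu_\pm)$ for $k=1$, and $\Delta(\bu_\pm)/(\Delta(\bv)^3V(\bu_\pm))$ for $k=2$. On $\cH_k$, the passage from partial fractions to the coefficients of the numerator has determinant $\pm\Delta(\bv)^{k^2}$. In both cases these factors multiply to $\pm\cC$. The remaining factor $d$ is the determinant of the map from the numerators of $F_\pm$ to $p_\pm$.

Let $s=0$. Then $\Pi_\pm$ is the identity on $\cH$, and the map is $1+(\Pi_+\cT_+,\Pi_-\cT_-)$. The second term sends all of $\cH\oplus\cH$ into $\cH_k\oplus\cH_k$. Hence $d$ equals the Fredholm determinant.

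For the bound, let $s\ge0$; the other case is symmetric. Compose the map with
\[
(h_+,h_-)\longmapsto\Bigl(\Pi h_+,\ h_-+\sum_{l=1}^s\frac{c_l(h_+)}{(z-v_1)\cdots(z-v_l)}\Bigr),\qquad h_\pm=\frac{p_\pm}{V^k},
\]
where $c_l(h_+)$ is the coefficient of $z^{l-1}$ in the polynomial part of $h_+$. This is a bijection onto $\cH_k\oplus\cH_k$. It has determinant $\pm1$ in the coefficients of the numerators, and norm at most $e^{C\sigma}$ in $L^2(\Gamma)$. On $\cH$ we have $\Pi_+=1$, while $\Pi_--1$ has rank at most $s$ and takes values in $\cH_1$. Also $\|\Pi_\pm\|\le e^{C\sigma}$. Thus $d=\pm\det(1+\mathcal K)$, where $\|\mathcal K\|\le e^{C\sigma}$ and the $(s+j)$-th singular value of $\mathcal K$ is at most $e^{C\sigma-j/C}$. Weyl's inequality gives $|d|\le e^{C\sigma^2}$.
\end{proof}

We apply the lemma to $\cD_1$ with $k=1$. By \eqref{axi}, the forms \eqref{D1} are $g_\pm(u)$, $u\in\bu_\pm$, where
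\[
g_\pm=\beta+\alpha^+\pm ie^{i\chi}(\alpha+\beta^-).\qquad\text{We take}\qquad F_\pm=\beta\pm i\Pi(e^{i\chi}\alpha).
\]
The map $(\alpha,\beta)\mapsto F$ is boundedly invertible on $\cH\oplus\cH$, because $\Pi e^{-i\chi}$ inverts $\Pi e^{i\chi}$. On $\cH_1\oplus\cH_1$ its determinant has modulus $2^n$. Hence
\begin{equation}\label{D1as}
|\cD_1|=2^n\,\cC\,|d^{(1)}| ,
\end{equation}
where $d^{(1)}$ is the number $d$ of the lemma.

For $\cD_2$ we take $k=2$ and put
\begin{gather*}
\tilde\phi=\phi-\omega\,\frac{\omega^+\psi^--\omega^-\psi^+}{\omega^++\omega^-},\qquad
\tilde\psi=\psi-\omega\,\frac{\psi^++\psi^-}{\omega^++\omega^-},\\
g_\pm=\tilde\phi\pm i\mu\tilde\psi-\frac{\phi^+\mp ie^{i\chi}\phi^-}{1\mp ie^{i\chi}},\qquad
F_\pm=\phi\pm i\Pi(\mu\psi).
\end{gather*}
At $u\in\bu_\pm$ we have $\omega=0$ and $\omega^+=-a^2\omega^-$. So the last form in \eqref{D2} is $(1+a(u))g_\pm(u)$. The first two forms are $[\tilde\phi+\omega^-\tilde\psi]_v$ and $[\tilde\phi-\omega^+\tilde\psi]_v$. They are related to $[g_\pm]_v$ by a $2\times2$ matrix whose determinant has modulus $\cos\chi(v)$. The determinant of $(\phi,\psi)\mapsto F$ on $\cH_2\oplus\cH_2$ has modulus $4^n\mu(\bv)^2$. Hence
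\begin{equation}\label{D2as}
|\cD_2|=4^n\mu(\bv)^2\prod_{v\in\bv}\cos\chi(v)\prod_{u\in\bu}|1+a(u)|\ \cC\,|d^{(2)}| .
\end{equation}

In both cases $\cT_\pm F=g_\pm-F_\pm$ satisfies the assumptions of the lemma. Indeed, each of its terms is a product of uniformly bounded operators, one of which is a shift by $\pm\eta$, or $(1-\Pi)e^{i\chi}$, or $(1-\Pi)\mu$. On $\cH$ these are integral operators whose kernels are analytic and uniformly bounded in a fixed neighborhood of $\Gamma$. Their singular values therefore decay exponentially.

For a fixed state the operators converge in trace norm. In the limit $\omega=\mu=1$, $\chi=0$ and $\omega_\pm=\kappa^{\pm1}$. With $\epsilon=\pm1$, the limiting operators in the two cases are
\begin{equation}\label{lim}
\cT_\epsilon F=\frac i2\sum_{\epsilon'}\bigl(\epsilon F^-_{\epsilon'}-\epsilon'F^+_{\epsilon'}\bigr)
\qquad\text{and}\qquad
\cT_\epsilon F=-\frac{F_\epsilon^+-\epsilon iF^-_\epsilon}{1-\epsilon i}.
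\end{equation}
The second system decouples, and its two components are related by $z\to-z$. The operator $\Pi_\epsilon$ followed by the shift by $\pm\eta$ tends to $\mathsf S^\pm_\epsilon$. By cyclicity of the Fredholm determinant,
\begin{equation}\label{dlim}
d^{(1)}\to d_1,\qquad d^{(2)}\to d_2^{\,2}.
\end{equation}

\subsection{The products}

We have $|1+a(u)|^2=2(1\pm\sin\chi(u))$ on $\bu_\pm$, and $|\omega^+|=\mu$ on the real axis. So \eqref{D1as} and \eqref{D2as} give
\begin{equation}\label{num}
\frac{|\cD_1\cD_2|}{|\omega^+(\bu)|}=16^n\,\cC^2\,|d^{(1)}d^{(2)}|
\exp\Bigl(\tfrac12(\nu_+-\nu_-)(\chi)-(\nu_++\nu_-)(\ln\mu)+O(n\delta^2)\Bigr).
\end{equation}
By \eqref{nu} the exponent is $O(\sigma\delta+n\delta^2)$.

Next, take the diagonal factors out of the Gaudin matrices. By lemma~\ref{L-roots}, the measures with masses $1/\Xi_{\bv}'(v_j)$ at $v_j$, and with masses $1/\Xi_{\bu}'(u_l)$ at $u_l$, tend to the Lebesgue measure on $[-q,q]$. So each of the three remaining determinants tends to $d_0$, uniformly in low states. We have $d_0>0$, since $K/2\pi$ has norm less than one on $L^2(-q,q)$. Therefore
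\begin{equation}\label{den}
\det\mathsf G_{\bu}(\det\mathsf G_{\bv})^2=(d_0^{\,3}+o(1))\,16^n(2\pi^2)^{2n}\,\xi'(\bu)\,\xi'(\bv)^2 .
\end{equation}

Now express every difference $x-y$ in $\cC^2$ through $\xi(x)-\xi(y)$. The function
\[
\Theta(x,y)=\ln\frac{\xi(x)-\xi(y)}{n(x-y)}
\]
converges with all derivatives, by \eqref{axi}. We obtain
\begin{equation}\label{chv}
\frac{\cC^2}{(2\pi^2)^{2n}\,\xi'(\bu)\,\xi'(\bv)^2}=\widetilde Z_+\widetilde Z_-
\exp\Bigl(-\sum_\pm(\nu_\pm\otimes\nu_\pm)(\Theta)\Bigr),
\end{equation}
where $\widetilde Z_\pm$ is $Z_\pm$ with the points $1,\dots,n$ replaced by $\xi(v_1),\dots,\xi(v_n)$. By \eqref{nu} the exponent is $O(\sigma^2)$. For a fixed state it tends to
\[
-\tfrac14\lim\bigl(\Theta(q,q)-\Theta(q,-q)\bigr)=-\tfrac14\ln\bigl(2q\rho(q)/D\bigr).
\]

It remains to compare $\widetilde Z_+\widetilde Z_-$ with $Z_+Z_-$. Regard $\ln(\widetilde Z_+\widetilde Z_-)$ as a function of the numbers $\xi(v_j)-j=O(\delta)$. Its Hessian has bounded absolute row sums, because all the points stay uniformly separated. Its gradient at zero has the components
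\[
\sum_{l\ne j}\frac4{j-l}-\sum_{u\in\bu}\frac2{j-\xi(u)} .
\]
For the ground state this is the sum over $l\ne j$ of $\frac4{j-l}-\frac2{j-l-1/4}-\frac2{j-l+1/4}$. The summand is odd in $j-l$ and is $O(|j-l|^{-3})$. So the component is $O(\min(j,n+1-j)^{-2})$, and the gradient has bounded $\ell^1$ norm. A low state has $O(\sqrt{N_0})$ particles and holes relative to the ground state, and each adds $O(\ln n)$ to this norm. Thus
\begin{equation}\label{ZZ}
\ln\frac{\widetilde Z_+\widetilde Z_-}{Z_+Z_-}=O\bigl(\delta+\delta\sqrt{N_0}\,\ln n+n\delta^2\bigr).
\end{equation}

The error terms in \eqref{num} and \eqref{ZZ} are bounded for low states and tend to zero for a fixed state. Substituting \eqref{dlim}--\eqref{ZZ} into \eqref{FF} proves proposition~\ref{P-as}.

\section{Final summations}\label{S-FS}

We now prove theorem~\ref{Main}. The inequality $A>0$ is proved in appendix~\ref{A-pos}.

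\subsection{Low states}

Let first $s_R=s_L=0$. Then all four parameters $\pm\tau_e$ have modulus $\frac14$. Let $M(\bu)$ be the product of the four factors $M_{\pm\tau_e}(\lambda^e_\pm)$. Proposition~\ref{P-as} and lemma~\ref{L-Z} give
\begin{equation}\label{dom}
n^{1/4}\cF(\bu)\le C\,M(\bu),\qquad\text{and}\qquad n^{1/4}\cF(\bu)\to A\,M(\bu)\quad\text{for a fixed state}.
\end{equation}
For empty partitions this is statement (i).

Let $c_k$ be the Fourier coefficients of the square integrable function
\[
(2\sin\pi x)^{-1/4}=(1-e^{2\pi ix})^{-1/8}(1-e^{-2\pi ix})^{-1/8}.
\]
By \eqref{Cauchy}, $c_k$ is the sum of $M$ over all quadruples of partitions with
\[
|\lambda^R_+|+|\lambda^R_-|-|\lambda^L_+|-|\lambda^L_-|=k .
\]
Let $m_k^{(0)}$ be the sum of $\cF(\bu)$ over the low states with $s_R=s_L=0$ and $k(\bu)=k$. By \eqref{level}, \eqref{dom} and dominated convergence, $n^{1/4}m_k^{(0)}$ is at most $Cc_k$ and tends to $Ac_k$. Hence
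\begin{equation}\label{main0}
\sum_k\bigl(n^{1/4}m_k^{(0)}-Ac_k\bigr)^2\to0 .
\end{equation}

Now let $(s_R,s_L)\ne(0,0)$, and put $y=2\tau_R^2+2\tau_L^2$. Then $y\ge\frac54$ and $\sigma^2\le Cy$. The functional equation of $G$ and Stirling's formula give
\[
G(1+\tau)^2G(1-\tau)^2\le(C+C|\tau|)^{2\tau^2},\qquad\tau\in\ZZ\pm\tfrac14 .
\]
So the Barnes functions in $Z_+Z_-$ contribute at most $(Cn^{1/4})^y$. By \eqref{Cauchy} with $1-t=(1+\Lambda\sqrt n)^{-1}$, the sum over partitions of total size at most $\Lambda\sqrt n$ is at most $e(1+\Lambda\sqrt n)^y$. The remaining factor in lemma~\ref{L-Z} is $n^{-y}$. The total weight of all these low states is therefore at most
\begin{equation}\label{other}
\sum_{(s_R,s_L)\ne(0,0)}\bigl(Cn^{-1/4}\bigr)^y=O(n^{-5/16})=o(n^{-1/4}).
\end{equation}

\subsection{The remaining states}

Lemmas~\ref{L-sum} and~\ref{L-roots}(b) give, for every $k$,
\begin{equation}\label{NF}
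\sum_{\bu:\ k(\bu)=k}N(\bu)\,\cF(\bu)\le C_0,
\end{equation}
where $C_0$ does not depend on $\Lambda$. If $j$ attains the minimum in $N(\bu)$, then $2|k(\bu)-nj|\le N(\bu)$. Let $m_k$ be the sum of $\cF(\bu)$ over all states with $k(\bu)=k$. By \eqref{series}, the $m_k$ are the Fourier coefficients of $\cP(xL)$.

Let $|k|\le n/2$. A state with $k(\bu)=k$ and $N(\bu)\le\Lambda\sqrt n$ has $j=0$ for large $n$, so it is low. By \eqref{NF}, the states that are not low contribute at most $C_0/(\Lambda\sqrt n)$ to $m_k$. These contributions sum to at most $1$ over $k$, so their squares sum to at most $C_0/(\Lambda\sqrt n)$. With \eqref{main0} and \eqref{other} this gives
\[
\limsup_{n\to\infty}\sum_{|k|\le n/2}\bigl(n^{1/4}m_k-Ac_k\bigr)^2\le\frac{C_0}\Lambda .
\]
Since $\Lambda$ is arbitrary, the limit is zero. In particular every Fourier coefficient of the positive measure $n^{1/4}\cP(xL)\,dx$ converges. This proves (ii).

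The averaging in (iii) multiplies $m_k$ by $\sin(\pi k/n)/(\pi k/n)$. This factor has modulus at most $1$ and tends to $1$ for fixed $k$. So the $\ell^2$ convergence on $|k|\le n/2$ is preserved. The factor is also at most $\mathrm{dist}(k,n\ZZ)/|k|$ in modulus, while \eqref{NF} gives $m_k\,\mathrm{dist}(k,n\ZZ)\le C_0$. Hence the modes with $|k|>n/2$ contribute at most
\[
n^{1/2}\sum_{|k|>n/2}\frac{C_0^2}{k^2}=O(n^{-1/2})
\]
to the squared norm of $n^{1/4}\overline\cP(xL)$. This proves (iii).

\section{Discussions}\label{S-D}

Formula \eqref{Amp} is easy to expand at strong coupling. Up to terms of order $c^{-2}$,
\[
\tr\mathsf S_\epsilon^\pm=\pm\frac{\epsilon q}{2ic},\qquad d_0=1-\frac{2q}{\pi c},\qquad
d_1=1-\frac qc,\qquad d_2=1-\frac q{2c},\qquad\frac{2q\rho(q)}D=1 .
\]
Since $q=\pi D+O(1/c)$, the additive constant of the entropy is
\[
-\ln A(\gamma)=-4\ln\bigl(G(\tfrac34)G(\tfrac54)\bigr)+\frac{2\pi-6}\gamma+O(\gamma^{-2}).
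\]
The first term is $0.4040\ldots$, in agreement with the free fermion constant of \cite{JK,CMV}. We also note that $\omega\to1$ for all low states. These states have no backflow, and this is why the exponent $\frac14$ does not depend on the coupling.

We have not proved \eqref{CC} pointwise in $\ell$ for the unaveraged purity. The umklapp states, with $k(\bu)$ near a nonzero multiple of $n$, are controlled here only by the sum rule. They are expected to give decaying oscillations \cite{CCEN}. Proposition~\ref{P-FF} applies to them, but $\chi$ is then not small, and section~\ref{S-LV} would need a new argument. Other R\'enyi indices are also outside our method.

Proposition~\ref{P-Pf} holds in every $GL(2)$-invariant model, including $XXX$ chains of any spin and rings of unequal length. It would be interesting to find its trigonometric version. The results of \cite{Sla15} suggest that the relative twist of the three vectors will need care there.

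\appendix

\section{Proof of lemma~\ref{L-sum}}\label{A-sum}

Describe a point of the doubled ring by a coordinate in $[0,L)$ and a label for the half that contains it. A wave function is then a function of $y\in[0,L]^{2n}$ with values in $(\mathbb C^2)^{\otimes2n}$. Let $\mathsf X_i$ and $\mathsf Z_i$ be the Pauli matrices that flip and measure the label of particle $i$. Consider the form
\[
\mathfrak q(\Phi)=\int\Bigl(|\nabla\Phi|^2+c\sum_{i<j}\delta(y_i-y_j)\langle\Phi,(1+\mathsf Z_i\mathsf Z_j)\Phi\rangle-2E(\bv)|\Phi|^2\Bigr)dy .
\]
On $H^1$ functions with $\Phi|_{y_i=L}=\mathsf X_i\Phi|_{y_i=0}$ it is the form of $H-2E(\bv)$ on the doubled ring. On periodic $H^1$ functions it is the same form for two separate rings. The function $\Phi_0$ is real and periodic, and it is an eigenfunction for the two separate rings. So $\mathfrak q(\Phi',\Phi_0)=0$ for every periodic $\Phi'\in H^1$.

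We have $\Phi_\ell=\prod_{i:\,y_i<\ell}\mathsf X_i\,\Phi_0$. Hence the components of $\Phi_0$ with fixed momentum are $h\Phi_0$, where
\[
h(y)=\frac1L\int_0^Le^{2\pi ik\ell/L}\prod_{i:\,y_i<\ell}\mathsf X_i\ d\ell,\qquad k\in\ZZ .
\]
The matrix function $h$ has three properties.
\begin{itemize}
\item It is Lipschitz, with $\|\partial_ih\|\le2/L$.
\item It satisfies $h|_{y_i=L}=\mathsf X_ih|_{y_i=0}$. So $h\Phi_0$ lies in the form domain of the doubled ring, and $h^*h$ is periodic.
\item On $y_i=y_j$ it involves $\mathsf X_i$ and $\mathsf X_j$ only through their product, so it commutes there with $\mathsf Z_i\mathsf Z_j$.
\end{itemize}
In the real basis that diagonalizes all $\mathsf X_i$, the matrix $h$ is diagonal and $\Phi_0$ is real. Expanding the gradient gives
\[
\mathfrak q(h\Phi_0)=\mathfrak q(h^*h\,\Phi_0,\Phi_0)+\int|(\nabla h)\Phi_0|^2dy\le2n\cdot\frac4{L^2}.
\]
The left side is the sum in the lemma.\qed

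\section{Proof of lemma~\ref{L-roots}}\label{A-roots}

For a function $p$ on $\mathbb R$ define its dressing by $\hat p(z)=p(z)+\frac1{2\pi}\int_{-q}^qK(z-y)\hat p(y)\,dy$. Sum this equation over the roots $\bx$ of any Bethe state on a ring of length $\cL$. This gives the exact identity
\begin{equation}\label{dress}
\sum_lp(x_l)-\frac\cL{2\pi}\int_{-q}^q\hat p\,dy=\sum_l\hat p(x_l)-\int_{-q}^q\hat p\,d\Xi_{\bx}.
\end{equation}
For all states of density $D$ we have $\cL/2\pi\le\Xi_{\bx}'\le C\cL$ and $|\Xi_{\bx}''|\le C\cL$.

(a) Define $q_n$ by $\Xi_{\bv}(\pm q_n)=\pm n/2$. For $h$ of bounded variation,
\[
\sum_jh(v_j)=\int_{-q_n}^{q_n}h\,d\Xi_{\bv}+O(1).
\]
Take $p=1$ in \eqref{dress}. Then $\hat p=2\pi\rho\ge1$, and the left side vanishes. Hence $q_n=q+O(1/L)$, and the same holds for $v_n$. Now take $h=K(z-\cdot)$. We see that $\Xi_{\bv}'/L$ satisfies the integral equation in \eqref{Lieb} with an error $O(1/L)$, as do its derivatives in $z$. This proves (a).

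(b) Take $p(z)=z^2-p_0$, with the constant $p_0$ chosen so that $\varepsilon=\hat p$ vanishes at $\pm q$. Then
\[
\varepsilon'(z)=2z+\frac1{2\pi}\int_0^q\bigl(K(z-y)-K(z+y)\bigr)\varepsilon'(y)\,dy .
\]
The kernel is positive for $z,y>0$, so $\varepsilon'(z)\ge2z$ for $z\ge0$. Thus $\varepsilon$ is negative inside $(-q,q)$ and positive outside, and $|\varepsilon(z)|\ge q\,\mathrm{dist}(z,\pm q)$.

Put $b_\pm=\Xi_{\bx}(\pm q)$. Extend $\varepsilon\circ\Xi_{\bx}^{-1}$ from $[b_-,b_+]$ by zero. This function is continuous, and its derivative has total variation $O(1/L)$. So its integral equals its sum over the lattice of quantum numbers, up to $O(1/L)$.

Call a lattice point a \emph{defect} if it is occupied and outside $[b_-,b_+]$, or vacant and inside. The right side of \eqref{dress} is the sum of $|\varepsilon\circ\Xi_{\bx}^{-1}|$ over the defects, up to $O(1/L)$. For $\bx=\bv$ it is $O(1/L)$, by (a). Subtracting twice this identity from the identity for $\bu$ gives
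\[
\mathcal N\le C+CL\bigl(E(\bu)-2E(\bv)\bigr),
\]
where $\mathcal N$ is the sum of the distances from the defects of $\bu$ to $\{b_-,b_+\}$.

Attach each defect to the nearer endpoint. Let $j_\pm$ be the number of occupied defects minus the number of vacant defects attached to $b_\pm$. The defects are distinct lattice points, so $j_\pm^2\le C(1+\mathcal N)$. Extend the block of lattice points in $[b_-,b_+]$ by $j_\pm$ points at the two ends; a negative number means removal. The new block has $2n$ points, so it is $\{J_l^0+j\}$ for some integer $j$. It can be transported to $\{J_l\}$ through the points $b_\pm$ at a cost at most $C(1+\mathcal N)$. The monotone matching has the least cost. Hence $N(\bu)\le C(1+\mathcal N)$.

(c) For $x\in\mathbb R^M$ put $J(x)_l=\Xi_{\bx}(x_l)$. The mean value theorem gives
\[
2\pi\bigl(J(x)-J(x')\bigr)=(\cL+\mathsf L)(x-x'),
\]
where $\mathsf L$ is a graph Laplacian with positive symmetric weights. The matrix $\cL(\cL+\mathsf L)^{-1}$ is doubly stochastic. Therefore
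\begin{equation}\label{Lip}
\|x-x'\|_p\le\frac{2\pi}\cL\,\|J(x)-J(x')\|_p,\qquad p=1,\infty .
\end{equation}
In particular $\sum_l|u_l-u_l^0|\le\pi N_0/L$, and it remains to treat $\bu^0$.

On the doubled ring the vector $(v_1,v_1,\dots,v_n,v_n)$ has quantum numbers $J_l^0\pm\frac12$. So \eqref{Lip} gives $|u_l^0-v_{\lceil l/2\rceil}|\le\pi/2L$. Let $x_j=\frac12(u^0_{2j-1}+u^0_{2j})$. Add the Bethe equations for $u^0_{2j-1}$ and $u^0_{2j}$, and expand $\theta$ around the differences of these midpoints. The linear terms cancel. Hence $\bx$ satisfies the equations of $\bv$ with errors $O(n/L^2)$, and \eqref{Lip} gives $x_j-v_j=O(L^{-2})$. Thus
\[
h(u^0_{2j-1})+h(u^0_{2j})-2h(v_j)=O(L^{-2}\|h\|_{C^2}),
\]
and summation over $j$ proves (c).\qed

\section{Proof of lemma~\ref{L-Z}}\label{A-Z}

For $x\in\ZZ\pm\frac14$ the reflection formula gives $2\pi^2\prod_{j=1}^n(x-j)^2=\Gamma(x)^2\Gamma(n+1-x)^2$. Therefore
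\[
Z=n^{-(\tau_R+\tau_L)^2}\Bigl(\frac{\Delta(\bx)\,G(n+1)}{\prod_i\Gamma(x_i)\Gamma(n+1-x_i)}\Bigr)^2 .
\]
For empty partitions the bracket is
\[
G(1+\tau_R)\,G(1+\tau_L)\,\frac{G(n'+1)\,G(n'+1+\tau_R+\tau_L)}{G(n'+1+\tau_R)\,G(n'+1+\tau_L)} .
\]
Since $(\ln G)''(x)=\ln x+O(1/x)$, the fraction is $n^{\tau_R\tau_L}(1+o(1))$ uniformly for $\tau_e=O(n^{1/4})$. This proves the lemma for empty partitions.

Now add the partitions. By the Weyl formula, $\Delta(\bx)$ is multiplied by the dimension of the irreducible $GL(n')$-module with highest weight $(\lambda^R_1,\lambda^R_2,\dots,-\lambda^L_2,-\lambda^L_1)$. This module is contained in the tensor product of the module $\lambda^R$ and the dual of the module $\lambda^L$. So its dimension is at most $\prod(n'+c_\square)/h_\square$, the product over the boxes of both partitions. For fixed partitions the Weyl formula shows that the two are asymptotically equal.

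The Gamma functions contribute $(\tau_R-c_\square)/(n'+\tau_L+c_\square)$ for each box of $\lambda^R$, and $(\tau_L-c_\square)/(n'+\tau_R+c_\square)$ for each box of $\lambda^L$. There are $O(n^{1/2})$ boxes, and each ratio $(n'+c_\square)/(n'+\tau_e+c_\square)$ is $1+O(n^{-3/4})$. The lemma follows.\qed

\section{Positivity of the amplitude}\label{A-pos}

We show that $d_2\ne0$ and $d_1\ne0$. By \eqref{lim}, it suffices to show that the corresponding homogeneous equations in $\cH$ have only the zero solution.

Suppose that $d_2=0$. Then there is a nonzero $F\in\cH$ such that
\[
g=F-\frac{F^+-iF^-}{1-i}
\]
is $\kappa$ times a function analytic inside $\Gamma$. Hence $F$ continues to $\mathbb C\setminus[-q,q]$, with singularities of order at most $\frac14$ at the endpoints, and $g(x+i0)=ig(x-i0)$ on $(-q,q)$.

Let $\varphi\in L^2(-q,q)$ be the jump of $F$, and let $\mathsf P_\pm$ be the projections onto positive and negative frequencies $k$. On the real axis $F(x\pm i0)=\pm\mathsf P_\pm\varphi$ and $F^\pm=\pm\mathsf P_\pm e^{-c|k|}\varphi$. The jump condition becomes
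\[
(\mathsf P_++i\mathsf P_-)(1-e^{-c|k|})\varphi=0\qquad\text{on }(-q,q).
\]
Take the scalar product with $\varphi$. The real and imaginary parts give $\mathsf P_\pm\varphi=0$. So $F=0$, a contradiction.

Suppose that $d_1=0$. Then there is a nonzero pair $\alpha,\beta\in\cH$ such that, with $\Psi=\alpha+\beta^-$, the functions $\kappa^{\mp1}(\Psi^+\pm i\Psi)$ are analytic inside $\Gamma$. Hence $\Psi$ is analytic off the two slits $[-q,q]$ and $[-q,q]+ic$. It vanishes at infinity and has singularities of order at most $\frac14$ at the endpoints. For $|x|<q$ it satisfies
\begin{equation}\label{glue}
\Psi(x+i0)=\Psi(x+ic-i0),\qquad\Psi(x-i0)=-\Psi(x+ic+i0).
\end{equation}
Also $\Psi\ne0$, since otherwise $\alpha=-\beta^-$ would be entire and hence zero.

These conditions are invariant under complex conjugation combined with the reflection in the line $\mathrm{Im}\,z=c/2$. So they have a nonzero solution $\Psi$ that is real on this line.

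Glue the upper bank of each slit to the lower bank of the other by translation. The Riemann sphere becomes a compact surface of genus one. At the two points that come from the endpoints, a local coordinate is the square root of the coordinate centred there. By \eqref{glue} and the growth conditions, $\Psi^2dz$ is a holomorphic differential on this surface. On a torus such a differential has no zeros. Hence $\Psi$ has no zeros off the slits, and $z\Psi(z)$ has a nonzero limit at infinity.

Then the real function $\Psi(x+ic/2)$ has opposite signs as $x\to+\infty$ and $x\to-\infty$, so it has a zero. This contradiction shows that $d_1\ne0$.\qed

\end{document}
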